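# Sharp relaxation of the random field Ising dynamics in the Griffiths phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Glauber dynamics for the random field Ising model on $\mathbb Z^d$, $d\ge2$. Weak spatial mixing in expectation alone implies that the worst-case mixing time at side length $n$ is at most $\exp(C(\log n)^{(d-1)/d})$, and this hypothesis is necessary. For Gaussian fields we prove a matching lower bound at every temperature below the critical temperature of the pure model. Where both apply, the averaged spin autocorrelation is $\exp(-\Theta((\log t)^{d/(d-1)}))$. In two dimensions the results hold for every strength of Gaussian disorder and every boundary condition, with no mixing hypothesis.

## 1. Introduction

### 1.1 Setting

Fix $d\ge2$ and $\beta>0$, and put $\alpha=(d-1)/d$. Distances are in $\ell^\infty$, $B_r(x)$ is the ball of radius $r$, and $\partial A$ is the set of nearest neighbours of $A$ outside $A$. For finite $A\subset\mathbb Z^d$ and $\eta\in\{\pm1\}^{\partial A}$, let

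$$\mu_A^\eta(\sigma)\propto\exp\Big(\sum_{\text{edges }xy\text{ meeting }A}J_{xy}\sigma_x\sigma_y+\sum_{x\in A}h_x\sigma_x\Big),\qquad \sigma=\eta\text{ on }\partial A .$$

In the random field Ising model (RFIM), $J\equiv\beta$ and the fields $h_x$ are i.i.d. We write $\mathbb P,\mathbb E$ for the disorder, and $\beta_c(d)$ for the critical point of the zero-field model. Define the boundary influences

$$\delta_A(x)=\mu_A^+(\sigma_x=1)-\mu_A^-(\sigma_x=1),\qquad \delta(x,r)=\delta_{B_r(x)}(x).$$

*Weak spatial mixing in expectation* is the condition

$$\mathbb E\,\delta(0,r)\le Ce^{-r/C}\quad\text{for all }r. \tag{WSM}$$

The *Griffiths phase* is the regime where (WSM) holds and $\beta>\beta_c(d)$.

Let $\Lambda_n=B_n(0)$, and let $\mathbb T_n$ be $\Lambda_n$ with periodic boundary. We also allow boundary conditions $\tau\in\{-1,0,1\}^{\partial\Lambda_n}$, where $0$ means free. We view $(\Lambda_n,\tau)$ as a model on $\mathbb Z^d$ by absorbing $\tau$ into the fields and setting $J=0$ on edges not contained in $\Lambda_n$. Call its influences $\delta_n^\tau(x,r)$. For families $\mathcal T_n$ of boundary conditions, the version of weak mixing that we use is

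$$\sup_{n,x}\ \mathbb E\max_{\tau\in\mathcal T_n}\delta_n^\tau(x,r)=o(r^{-d}). \tag{B}$$

For free boundary, (B) follows from the weak spatial mixing hypothesis of [1, Definition 1.1].

Glauber dynamics resamples each spin at rate one from its conditional law. In finite volume, $t_{\rm mix}$ is the worst-case total variation mixing time and $t_{\rm rel}\le t_{\rm mix}/\log2$ is the inverse spectral gap. On $\mathbb Z^d$, with semigroup $P_t$, put

$$\psi(t)=\tfrac12\big(P_t\sigma_0(+)-P_t\sigma_0(-)\big),\qquad \mathcal A(t)=\mathbb E\operatorname{Cov}_\mu(\sigma_0,P_t\sigma_0).$$

Here $\mu$ is the Gibbs measure, which is almost surely unique under (WSM). By monotonicity, $\mathcal A(t)\le2\,\mathbb E\psi(t)$.

### 1.2 Previous results

El Alaoui, Eldan, Gheissari and Piana [1] asked how fast the dynamics relaxes in the Griffiths phase. They proved the following.

- Under weak spatial mixing, $t_{\rm mix}\le\exp(O((\log n)^{d-1}))$, which is superpolynomial for $d\ge3$. They also obtained a weak Poincaré inequality and a polynomial-time approximate sampler.
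- Under *strong* spatial mixing in expectation, $t_{\rm rel}\le\exp(O((\log n)^{\alpha}(\log\log n)^{d-1}))$.
- For Gaussian fields, $t_{\rm mix}\ge\exp(c(\log n)^{\alpha/4})$ if $\beta$ is large, or if $d=2$ and $\beta>\beta_c$.

They conjectured that the true order is $\exp((\log n)^{\alpha+o(1)})$ [1, §6].

Han [2] extended the weak Poincaré and sampling results to graphs of stretched-exponential growth, and proved polynomial mixing at strong disorder on bounded-degree graphs. Without disorder, weak mixing implies exponential relaxation for monotone systems, by Martinelli and Olivieri [3]. The recent works [4, 5] dispense with strong mixing for some non-monotone models. The results [3, 4, 5] rely on spatially uniform decay of correlations, which rare regions destroy.

The law $\exp(-C(\log t)^{d/(d-1)})$ goes back to the 1980s. Dhar, Randeria and Sethna [6] derived it as a lower bound for dilute magnets. For random interactions under a strong mixing hypothesis, Cesi, Maes and Martinelli [7] proved upper bounds of this form, up to powers of $\log\log t$ in the exponent; see also [8]. In $d=2$ they obtained the rate $\exp(-m(\log t)^2)$ for disordered magnets with sufficiently small averaged boundary influence [9].

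### 1.3 New results

Constants $c,C>0$ may depend on $d$, $\beta$, the law of the disorder and the rate in (B).

**Theorem 1 (upper bounds).** Let the field law be arbitrary.

**(a)** Under (WSM), for large $n$, with probability at least $1-n^{-2}$,
$$t_{\rm mix}(\mathbb T_n)\le\exp\big(C(\log n)^{(d-1)/d}\big).$$
Under (B), the same holds for $\max_{\tau\in\mathcal T_n}t_{\rm mix}(\Lambda_n,\tau)$.

**(b)** Under (WSM), for large $t$,
$$\mathbb E\psi(t)\le\exp\big(-c(\log t)^{d/(d-1)}\big).$$
Almost surely, $\psi(t)\le\exp\big(-t\,e^{-C(\log t)^{(d-1)/d}}\big)$ for all large $t$.

**(c)** Under (WSM), the restriction of $\mu$ to $\Lambda_n$ can be sampled exactly with $O(|\Lambda_n|)$ spin updates, in expectation over the disorder and the algorithm. Under (B), the same holds for the Gibbs measure of $(\Lambda_n,\tau)$, $\tau\in\mathcal T_n$.

**Theorem 2 (matching lower bounds).** Let $\beta>\beta_c(d)$. Suppose $h_0$ has a density bounded away from zero on every compact interval, as any nondegenerate Gaussian does. For large $n$, with probability at least $1-e^{-\sqrt n}$,
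$$t_{\rm rel}\ge\exp\big(c(\log n)^{(d-1)/d}\big)$$
on $\mathbb T_n$ and on $(\Lambda_n,\tau)$ for every $\tau$. If (WSM) holds, then $\mathcal A(t)\ge\exp(-C(\log t)^{d/(d-1)})$ for large $t$.

**Theorem 3 (weak mixing is necessary).** There is $c=c(d)>0$ such that, if (WSM) fails, then $\mathbb P\big(t_{\rm mix}(\mathbb T_n)\ge cn/\log n\big)\ge c$ for all large $n$.

**Theorem 4 (the plane).** Let $d=2$, and let $h_0$ be Gaussian with any mean and any positive variance. For every $\beta$, all conclusions of Theorem 1 hold, with $\mathcal T_n$ the set of all boundary conditions. If $\beta>\beta_c(2)$, then almost surely, uniformly in the boundary condition,
$$\log t_{\rm mix}\asymp\log t_{\rm rel}\asymp\sqrt{\log n}.$$
Moreover $-\log\mathcal A(t)\asymp(\log t)^2$.

Theorems 1 and 2 prove the conjecture of [1] under the weaker of its two mixing hypotheses, and with no $o(1)$ in the exponent. Theorems 1 and 3 also hold, with the same proofs, for i.i.d. couplings $J_e\in[0,\beta]$ independent of the fields. They therefore cover dilute and random-bond ferromagnets.

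We do not identify the constants in the exponents. For $d\ge3$ we do not address the equilibrium question of exactly where (WSM) holds. It is known to hold at every temperature when the disorder is strong; see [1].

### 1.4 The two main ideas

**Upper bound.** The slowdown near a site is governed by the *total influence* $s=\sum_y\delta(y,w)$ in a neighbourhood of that site. This quantity has an exponential tail (§3). In every environment, the local coupling time is at most $\exp(Cs^{\alpha})$ (§4). The exponent arises because cutting a box of side $\ell$ costs about $\min(\ell^{d-1},s/\ell)$, which peaks at $\ell=s^{1/d}$.

**Lower bound.** We need a slow cube of side $\ell$ that occurs with probability $e^{-O(\ell^d)}$. Forcing its fields to be negligible is too expensive, while typical fields of fixed strength destroy phase coexistence when $d=2$. Instead we write the pure model as an exact mixture of slightly colder models with fields, each of which gives *exactly* equal weight to the two signs of the magnetization (§6). The mixture inherits the pure model's bottleneck, and its fields are spread over a set of volume $e^{-O(\ell^d)}$.

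## 2. Standard facts

Unless a probability over the disorder is mentioned, §§2–4 concern arbitrary fields and arbitrary couplings $J_e\in[0,\beta]$. Constants there depend only on $d$ and $\beta$.

By FKG, $\mu_A^\eta$ is positively associated and increasing in $\eta$. Hence $\delta_A(x)$ decreases as $A$ grows.

We couple all chains monotonically, using common clocks and common uniform variables. Let $\psi_A(t,x)$ be the probability that two chains in $A$ disagree at $x$ at time $t$, when one has all initial and boundary spins $+$ and the other has all of them $-$. It decreases in $A$ and in $t$, and it is at least $\delta_A(x)$. These two chains sandwich every chain that performs the same updates in $A$.

**(F1) Comparison.** We have $t_{\rm rel}=\sup_f\operatorname{Var}(f)/\mathcal E(f)\ge1$, where $\mathcal E(f)=\sum_x\mu(\operatorname{Var}_xf)$. Changing the Hamiltonian by a function bounded by $b$ changes $t_{\rm rel}$ by a factor of at most $e^{4b}$. For a product measure, $t_{\rm rel}$ is the maximum over the factors. In particular $t_{\rm rel}(\mu_A^\eta)\le e^{C|A|}$.

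**(F2) Mixing and coupling.** From any initial state, the law at time $2t$ is within $\exp(C|A|-t/t_{\rm rel})$ of $\mu_A^\eta$ in total variation. The same expression bounds the probability that two coupled chains with boundary condition $\eta$ have not coalesced by time $2t$.

To see this, note that every clock rings by time $t$ except with probability $|A|e^{-t}$. All conditional probabilities of a given value of a given spin agree up to a factor $e^C$, whatever its field. Considering the last update at each site shows that, given that all clocks have rung, the law at time $t$ has density at most $e^{C|A|}$ with respect to $\mu_A^\eta$. Now apply the $L^2$ contraction for a further time $t$. For coalescence, sum over sites the differences between the marginals of the top and bottom chains.

**(F3) Censoring** (Peres and Winkler [10]). Suppose the updates in a deterministic space-time set are suppressed. Then the law of the chain started from all $+$ increases stochastically, and the law of the chain started from all $-$ decreases. Thus $\psi_A(t,x)$ is at most the disagreement probability at $x$ of the two censored chains.

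**(F4) Finite speed.** Suppose two coupled chains have the same initial spins and update rules in $B_r(x)$. If $t\le r/(2de^2)$, they disagree at $x$ at time $t$ with probability at most $(2dt)^r/r!\le e^{-r}$. This follows by counting paths whose clocks ring in order.

## 3. The total influence has an exponential tail

### 3.1 Disagreement percolation

We use a form of the disagreement representation of Aizenman, Harel and Peled [11], which builds on ideas of van den Berg and of Sheffield.

Let $A$ be finite and let $\eta\ge\eta'$. Sample independently $\sigma\sim\mu_A^\eta$, $\sigma'\sim\mu_A^{\eta'}$, and $\xi_e\sim\mathrm{Bernoulli}(1-e^{-4J_e})$ for the edges meeting $A$. A path is *active* if $\sigma>\sigma'$ at all its vertices and $\xi=1$ on all its edges. Let $\mathcal C$ be the set of sites of $A$ joined to $\partial A$ by an active path. Write $\mathbf P$ for this law, and $\mathbf P_A$ when $(\eta,\eta')=(+,-)$.

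**Lemma 5.** Let $y\in A$ and $H\subset A$.

**(i)** $\mathbf P(y\in\mathcal C)=\mu_A^\eta(\sigma_y=1)-\mu_A^{\eta'}(\sigma_y=1)$. The total variation distance between the laws of $\sigma_H$ and $\sigma'_H$ is at most $\mathbf P(\mathcal C\cap H\ne\emptyset)$.

**(ii)** $\mathbf P(\mathcal C\cap H=\emptyset)\ge\exp\big(-C\sum_{y\in H}\delta_A(y)\big)$.

**(iii)** Suppose $H_i\subset A_i\subset A$, where the $A_i$ are disjoint and no edge joins two of them. Then
$$\mathbf P(\mathcal C\text{ meets every }H_i)\le\prod_i\mathbf P_{A_i}(\mathcal C\cap H_i\ne\emptyset).$$

*Proof.* (i) Put $u=(\sigma+\sigma')/2$ and $v=(\sigma-\sigma')/2$. Then $\sigma_x\sigma_y+\sigma'_x\sigma'_y=2u_xu_y+2v_xv_y$, and the field terms involve only $u$. So, given $u$, the restriction of $v$ to $\{u=0\}$ is a zero-field Ising model with couplings $2J$ and plus boundary spins.

The edges with $\xi_{xy}=1$ and $v_x=v_y\ne0$ form its Edwards–Sokal bond configuration. Given $u$ and these bonds, $\mathcal C$ is the union of the clusters attached to $\partial A$, and the other clusters carry independent uniform signs. Hence, given $\mathcal C$, the restrictions of $\sigma$ and $\sigma'$ to $A\setminus\mathcal C$ have the same law. On $\mathcal C$ we have $\sigma=1$ and $\sigma'=-1$. Both claims follow.

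(ii) The family $(\sigma,-\sigma',\xi)$ is positively associated, and the events $\{y\notin\mathcal C\}$ are decreasing in it. So
$$\mathbf P(\mathcal C\cap H=\emptyset)\ge\prod_{y\in H}\big(1-\mathbf P(y\in\mathcal C)\big).$$
Each factor is at least $e^{-8d\beta}$, because $y\notin\mathcal C$ when $\xi$ vanishes on all edges at $y$. Each factor is therefore at least $\exp(-C\,\mathbf P(y\in\mathcal C))$. By (i), $\mathbf P(y\in\mathcal C)\le\delta_A(y)$.

(iii) If $\mathcal C$ meets $H_i$, then an active path inside $A_i$ joins $H_i$ to $\partial A_i$. Given both configurations outside $\bigcup_iA_i$, these events are independent. Each is increasing in $(\sigma,-\sigma',\xi)$, so its conditional probability is largest for the boundary conditions $(+,-)$. ∎

### 3.2 Renormalization

Put $m=4^d$ and $\varepsilon_0=(2de^4)^{-m}$. An *$R$-block* is a cube $K=Rz+\{0,\dots,R-1\}^d$ with $z\in\mathbb Z^d$, and $\hat K$ is its $R$-neighbourhood. The residue of $z$ modulo $4$ splits the blocks into $m$ classes. Within a class, the sets $\hat K$ are disjoint and no edge joins two of them.

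We say that the finite-size condition $\mathrm{FS}(R)$ holds if there are random variables $q_K$ with

$$q_K\ge\min\Big(1,\sum_{y\in K}\delta(y,R)\Big),\qquad \mathbb Eq_K\le\varepsilon_0, \tag{1}$$

where $q_K$ depends only on the disorder at the sites of $\hat K$ and the edges meeting $\hat K$.

For an integer $s$ we always write $w=\lceil(\log s)^2\rceil$.

**Lemma 6.** For $r\ge3R$ put $k(r)=\lfloor r/R\rfloor-2$.

**(a)** If $\sum_{z\in K}\delta(z,R)\le\varepsilon_0$ for every $R$-block $K\subset B_r(y)$, then $\delta(y,r)\le e^{-k(r)}$.

**(b)** If $\mathrm{FS}(R)$ holds, then $\mathbb E\,\delta(y,r)\le e^{-k(r)}$.

**(c)** Suppose $\mathrm{FS}(R)$ holds and $s\ge s_0(d,R)$. For each $x$ there is an event determined by $(q_K)$, of probability at least $1-2e^{-s/(mR^d)}$, on which
$$\sum_{y\in B_{s^3}(x)}\delta(y,w)\le s. \tag{2}$$

*Proof.* For a set $\Gamma$ of blocks, put $q(\Gamma)=\prod_{K\in\Gamma}q_K^{1/m}$. Suppose $\hat K\subset A$ for all $K\in\Gamma$. By Lemma 5(i), $\mathbf P_{\hat K}(\mathcal C\cap K\neq\emptyset)\le q_K$. Apply Lemma 5(iii) to each class and take the geometric mean of the $m$ bounds:

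$$\mathbf P_A(\mathcal C\text{ meets every }K\in\Gamma)\le q(\Gamma). \tag{3}$$

Under $\mathrm{FS}(R)$, Hölder's inequality and independence within each class give

$$\mathbb Eq(\Gamma)\le\varepsilon_0^{|\Gamma|/m}. \tag{4}$$

Suppose $y\in\mathcal C$ and $B_r(y)\subset A$. Follow an active path from $y$ until it reaches distance $r-2R$. This shows:

$(*)$ The block of $y$ lies in a connected set of $k(r)$ blocks $K$, each of which meets $\mathcal C$ and satisfies $\hat K\subset B_r(y)$.

At most $(2de)^j$ connected sets of $j$ blocks contain a given block, and $2de\,\varepsilon_0^{1/m}=e^{-3}$. Since $\delta(y,r)=\mathbf P_{B_r(y)}(y\in\mathcal C)$, a union bound using (3) proves (a). Using (4) as well proves (b).

For (c), let $r=\lfloor w/2\rfloor$ and $k=k(r)$. Cover $B_{s^3}(x)$ by the $r$-blocks $V$ that meet it, and let $\hat V$ be the $r$-neighbourhood of $V$. For $y\in V$ we have $B_r(y)\subset\hat V\subset B_w(y)$. Hence
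$$Z_V:=\sum_{y\in V}\delta(y,w)\le\mathbf E_{\hat V}|\mathcal C\cap V|.$$

Consider the $R$-blocks $K$ that meet $\mathcal C$ and satisfy $\hat K\subset\hat V$. Let $\Gamma_*$ be the union of the connected components of this set that have at least $k$ blocks. By $(*)$, $|\mathcal C\cap V|\le R^d|\Gamma_*|$. Jensen's inequality and (3) give
$$e^{Z_V/R^d}\le\mathbf E_{\hat V}e^{|\Gamma_*|}\le G_V:=\sum_\Gamma e^{|\Gamma|}q(\Gamma).$$
The sum is over all sets of blocks with $\hat K\subset\hat V$ whose components all have size at least $k$, including the empty set. Applying (4) and decomposing $\Gamma$ into components,
$$\mathbb EG_V\le\exp\Big(|\hat V|\sum_{j\ge k}e^{-2j}\Big)\le\exp\big(|\hat V|e^{-k}\big).$$

The variables $G_V$ are independent within each of the $m$ classes of $r$-blocks. Put $G=\prod_VG_V^{1/m}$. By Hölder's inequality,
$$\mathbb EG\le\exp(Cs^{3d}e^{-k})\le2$$
for large $s$, because $k\sim(\log s)^2/(2R)$. Finally, $\sum_VZ_V\le mR^d\log G$, so Markov's inequality proves (c). ∎

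## 4. A deterministic relaxation criterion

**Proposition 7.** There are $C_1$ and $s_1$, depending only on $d$ and $\beta$, such that the following holds in every environment. If $s\ge s_1$ and (2) holds, then
$$\psi_{B_{s^2}(x)}\big(e^{C_1s^\alpha},x\big)\le2^{-s}.$$

*Proof.* Take $x=0$, write $B_r=B_r(0)$, and put $L=\lceil s^{1/d}w^{2d}\rceil$.

**Step 1: boxes of side at most $L$.** Let $T(\ell)$ be the largest relaxation time of a rectangle in $B_{s^2}$ with all sides at most $\ell$, over all $\pm1$ boundary conditions. We claim that

$$T(L)\le e^{Cs^\alpha}. \tag{5}$$

We use the classical bisection scheme (see [12]), with the total influence in place of strong mixing.

Let $\ell\ge100w$, and let $A$ be such a rectangle with Gibbs measure $\nu$. Suppose one side has length $b>3\ell/4$. Choose coordinates so that this side is $1\le y_1\le b$, and set
$$X=\{y\in A:y_1\le\lceil b/4\rceil\},\qquad Y=\{y\in A:y_1>\lfloor3b/4\rfloor\}.$$
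The rectangles $A\setminus X$ and $A\setminus Y$ have first side at most $3\ell/4$.

There are at least $\ell/5$ layers $\{y\in A:y_1=j\}$ with $b/3\le j\le2b/3$. By (2), one of them, $H$, satisfies $\sum_{y\in H}\delta(y,w)\le5s/\ell$. All but at most $2dw\ell^{d-2}$ sites $y\in H$ have $B_w(y)\subset A\setminus Y$. Hence
$$\sum_{y\in H}\delta_{A\setminus Y}(y)\le\Phi(\ell):=\min(\ell^{d-1},5s/\ell)+2dw\ell^{d-2}.$$

Apply Lemma 5 in $A\setminus Y$, with boundary conditions that equal the given one outside $A$ and equal $+$ and $-$, respectively, on $Y$. An active path to the boundary must end in $Y$, so $\mathcal C$ can reach $X$ only through $H$. Parts (i) and (ii) give

$$\big\|\nu(\sigma_X\in\cdot\mid\sigma_Y=+)-\nu(\sigma_X\in\cdot\mid\sigma_Y=-)\big\|_{\rm TV}\le1-\kappa,\qquad\kappa=e^{-C\Phi(\ell)}. \tag{6}$$

Let $\Pi_X,\Pi_Y$ be the conditional expectations given $\sigma_X,\sigma_Y$. Let $\rho$ be the norm of $\Pi_X\Pi_Y$ on mean-zero functions. If $g(\sigma_Y)$ is increasing, then so is $\Pi_Y\Pi_Xg$. By (6), its oscillation is at most $(1-\kappa)$ times that of $g$. Every function of $\sigma_Y$ is a difference of two increasing ones. So the oscillation of $(\Pi_Y\Pi_X)^jg$ is $O((1-\kappa)^j)$ for every $g$. Taking $g$ to be an eigenfunction gives $\rho^2\le1-\kappa$.

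For mean-zero $f$, put $a=\|\Pi_Xf\|^2+\|\Pi_Yf\|^2$. Then
$$a=\langle f,\Pi_Xf+\Pi_Yf\rangle\le\|f\|\sqrt{(1+\rho)a},$$
so $a\le(1+\rho)\|f\|^2$. Therefore
$$\nu\big[\operatorname{Var}(f\mid\sigma_X)\big]+\nu\big[\operatorname{Var}(f\mid\sigma_Y)\big]=2\|f\|^2-a\ge\tfrac\kappa2\operatorname{Var}_\nu f .$$
It follows that $t_{\rm rel}(\nu)$ is at most $4/\kappa$ times the largest relaxation time of $A\setminus X$ or $A\setminus Y$. Splitting each coordinate at most once, we obtain
$$T(\ell)\le\big(4e^{C\Phi(\ell)}\big)^d\,T(3\ell/4).$$

Iterate along $\ell_j=(3/4)^jL$ until $\ell_j<100w$. There (F1) gives $T(\ell_j)\le e^{Cw^d}$. The terms $\min(\ell_j^{d-1},5s/\ell_j)$ decay geometrically on both sides of $\ell_j\approx s^{1/d}$, so their sum is $O(s^\alpha)$. The other terms contribute $O(wL^{d-2}\log L)=o(s^\alpha)$. This proves (5).

**Step 2: a grid with few bad sites.** Call a $w$-block $K\subset B_{s^3}$ *heavy* if $\sum_{y\in K}\delta(y,w)>\varepsilon_0$. By (2), there are at most $s/\varepsilon_0$ heavy blocks. Let $\mathcal B$ be the set of sites within distance $w^2$ of a heavy block. Then $|\mathcal B|\le Csw^{2d}$. Lemma 6(a), with $R=w$, gives

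$$\delta(y,w^2)\le e^{2-w}\qquad\text{for }y\in B_{s^2}\setminus\mathcal B. \tag{7}$$

For $a\in\{0,\dots,L-1\}$, consider the grid of walls
$$W=\{y:\ y_i\equiv a \bmod L\text{ for some }i\}.$$
By averaging, we can choose $a$ so that
$$|W\cap\mathcal B|\le d|\mathcal B|/L\le Cs^\alpha.$$

Consider the cubes $\{y:|y_i-a|<jL\text{ for all }i\}$ with $1\le j\le|\mathcal B|+s+1$. They contain the origin, and their boundaries are disjoint subsets of $W$. For large $s$, the cubes and their boundaries lie in $B_{s^2}$. So we can choose $s+1$ of them,
$$Q_0\supset Q_1\supset\dots\supset Q_s,$$
whose boundaries avoid $\mathcal B$. Put
$$U_k=Q_k\setminus(W\setminus\mathcal B),\qquad F_k=(Q_k\cup\partial Q_k)\setminus U_k .$$
Then $\partial U_k\subset F_k$ and $F_k\cap\mathcal B=\emptyset$.

The set $U_k$ consists of cubes of side $L-1$, joined through at most $Cs^\alpha$ wall sites. Replace the spins at these wall sites by $+1$ in every interaction term. This changes the Hamiltonian by $O(s^\alpha)$. The resulting measure is a product of single spins and Gibbs measures on the cubes. By (F1) and (5),

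$$\max_\eta t_{\rm rel}(\mu_{U_k}^\eta)\le e^{Cs^\alpha}. \tag{8}$$

**Step 3: censoring.** Let $t_*=e^{C's^\alpha}$ with $C'$ large. Run the two extremal chains in $B_{s^2}$ for $s$ rounds. Round $k$ has two phases, each of length $t_*$:

1. Allow updates only in $Q_{k-1}$.
2. Allow updates only in $U_k$.

This schedule depends only on the environment, so (F3) applies.

Condition on the two states at the start of round $k$. For $y\in F_k$ we have $B_{w^2}(y)\subset Q_{k-1}$, because $L>w^2$. By (7), (F1) and (F2), the chains disagree at $y$ after the first phase with probability at most
$$\psi_{B_{w^2}(y)}(t_*,y)\le e^{2-w}+2\exp\big(Cw^{2d}-t_*e^{-Cw^{2d}}\big).$$
Since $|F_k|\le(2s^2+1)^d$ and $w\ge(\log s)^2$, the chains agree on all of $F_k$ with probability at least $3/4$.

On that event they have the same boundary condition on $U_k$ throughout the second phase. By (8) and (F2), they then coalesce in $U_k$ with probability at least $3/4$.

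Thus, whatever happened earlier, round $k$ ends with agreement on $Q_k\cup\partial Q_k$ with probability at least $1/2$. All later updates lie in $Q_k$, so this agreement persists. After $s$ rounds the chains disagree at the origin with probability at most $2^{-s}$. The total time is $2st_*\le e^{C_1s^\alpha}$. ∎

## 5. Proofs of Theorems 1 and 3

**Proof of Theorem 1.** Condition (WSM) implies $\mathrm{FS}(R)$ for a large fixed $R$, with $q_K=\sum_{y\in K}\delta(y,R)$. Under (B), the variables
$$q_K=\sum_{y\in K}\max_{\tau\in\mathcal T_n}\delta_n^\tau(y,R)$$
satisfy (1) for all $\tau\in\mathcal T_n$ at once, with $R$ independent of $n$. Lemma 6(c) and Proposition 7 give, for all $x$ and all large $s$,

$$\mathbb P\Big(\psi_{B_{s^2}(x)}\big(e^{C_1s^\alpha},x\big)>2^{-s}\Big)\le2e^{-cs}. \tag{9}$$

Under (B), the same bound holds with a maximum over $\tau$ inside the probability.

(a) Take $s=\lceil C_2\log n\rceil$ with $C_2$ large. Since $s^2<n$, the bound (9) also holds at every site of $\mathbb T_n$. By a union bound, with probability at least $1-n^{-2}$ the exceptional event in (9) occurs at no site. In that case the chains from all initial states have coalesced by time $e^{C_1s^\alpha}$, except with probability $|\Lambda_n|2^{-s}\le1/4$.

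(b) Take $s=\lfloor(C_1^{-1}\log t)^{1/\alpha}\rfloor$ in (9). For large $t$ we have $s^2\le t$, so

$$\mathbb E\,\psi_{B_t(x)}(t,x)\le2^{-s}+2e^{-cs}\le\exp\big(-c(\log t)^{1/\alpha}\big). \tag{10}$$

This gives the averaged bound.

For the almost sure bound, build each $\mathbb T_n$ from the disorder in $\Lambda_n$. By Borel–Cantelli, the bound in (a) holds for all large $n$. Take $n=\lceil2de^2t\rceil+1$. By (F4) and submultiplicativity of the distance to equilibrium,
$$\psi(t)\le2\cdot2^{-\lfloor t/t_{\rm mix}(\mathbb T_n)\rfloor}+2e^{-t}.$$
The claim follows.

(c) We use local coupling from the past [13, 14]. Fix one realization of the updates on $\mathbb Z^d\times(-\infty,0]$, generated as needed. For each $x\in\Lambda_n$ and $k=1,2,\dots$, run the two extremal chains in $B_{2^k}(x)$ from time $-2^k$ to time $0$. Stop at the first $k$ for which they agree at $x$, and output that spin.

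By sandwiching, the output coincides with the time-zero state of any chain started sufficiently far in the past. Starting that chain from equilibrium shows that the output is an exact sample.

The number of updates at stage $k$ has second moment at most $e^{Ck}$. By (10), stage $k$ is reached with averaged probability at most $Ce^{-ck^{1/\alpha}}$. Since $1/\alpha>1$, Cauchy–Schwarz bounds the expected cost per site by a constant. ∎

**Proof of Theorem 3.** Let $R=\lfloor n/3\rfloor$, $t=R/(2de^2)$ and $K=\{0,\dots,R-1\}^d$. Suppose $t_{\rm mix}(\mathbb T_n)<cn/\log n$, with $c=c(d)$ small. By (F4), for every $y\in K$ and large $n$,
$$\delta(y,R)\le\psi_{B_R(y)}(t,y)\le2\cdot2^{-\lfloor t/t_{\rm mix}(\mathbb T_n)\rfloor}+2e^{-R}\le n^{-d-1}.$$
Hence
$$\mathbb E\min\Big(1,\sum_{y\in K}\delta(y,R)\Big)\le\mathbb P\big(t_{\rm mix}(\mathbb T_n)\ge cn/\log n\big)+\frac1n .$$
If (WSM) fails, then $\mathrm{FS}(R)$ fails by Lemma 6(b). By translation invariance, the left side then exceeds $\varepsilon_0$. ∎

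## 6. The lower bound

We use one input on the pure model. Let $\Lambda$ be a cube of odd side $\ell$. Put $N=\ell^d$ and $M=\sum_{x\in\Lambda}\sigma_x$.

**Surface-order large deviations.** For every $\beta_0>\beta_c(d)$ there is $\gamma>0$ such that the zero-field measure $\nu_0$ on $\Lambda$, with free boundary and coupling $\beta_0$, satisfies

$$\nu_0(|M|=1)\le e^{-\gamma\ell^{d-1}}\qquad\text{for all large odd }\ell. \tag{11}$$

For $d=2$, see [15]. For $d\ge3$, this is Pisztora's theorem [16], combined with Bodineau's results [17].

### 6.1 Strengthening one edge while keeping the balance

The idea of decomposing a measure by tilts that preserve the mean of a test function comes from the localization method, in particular from Eldan, Koehler and Zeitouni [18]. We need a version that stays within nearest-neighbour models and controls the density of the fields.

**Lemma 8.** There are $\theta_0,C_3>0$, depending only on $d$ and $\beta$, with the following property. Let $\nu$ be an Ising measure on $\Lambda$ with free boundary, couplings in $[\beta/2,\beta]$ and fields in $[-1,1]$. Let $f$ be increasing with $\nu(f)=0$. Let $uv$ be an edge and let $0<\theta\le\theta_0$. Then there is a random pair $(a,b)$ such that the probability measure
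$$\nu'(\sigma)\propto\nu(\sigma)\exp\big(\operatorname{artanh}(\theta)\,\sigma_u\sigma_v+a\sigma_u+b\sigma_v\big)$$
has the following properties:

1. The average of $\nu'$ is $\nu$.
2. $\nu'(f)=0$ always.
3. $|a|,|b|\le C_3\sqrt\theta$, and $a$ has a density bounded by $C_3/\sqrt\theta$.

*Proof.* The function $g=\nu(f\mid\sigma_u,\sigma_v)$ is increasing and has mean zero. Assume first that $g\not\equiv0$, and rescale $f$ so that $g$ has oscillation one. Put
$$g_u=\nu(f\sigma_u),\qquad g_v=\nu(f\sigma_v),\qquad z=\nu(f\sigma_u\sigma_v).$$
These numbers have absolute value at most one.

We claim that $g_u,g_v\ge c$. Up to an additive constant, $g$ is a convex combination of the indicators of
$$\{\sigma_u=\sigma_v=1\},\quad\{\sigma_u=1\},\quad\{\sigma_u=1\text{ or }\sigma_v=1\},\quad\{\sigma_v=1\}.$$
The four probabilities $\nu_{\pm\pm}$ of the values of $(\sigma_u,\sigma_v)$ are at least $c$. So the first three indicators have covariance at least $c$ with $\sigma_u$. The fourth does too, because FKG for the model without the edge $uv$ gives $\nu_{++}\nu_{--}\ge e^{2\beta}\nu_{+-}\nu_{-+}$. Hence $g_u=\operatorname{Cov}(g,\sigma_u)\ge c$. The same argument applies to $g_v$.

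Put $p_u=g_u+\theta g_v$ and $p_v=g_v+\theta g_u$. Both lie in $[c,2]$. Let $\zeta$ be uniform on the interval determined by
$$E\zeta=-\theta z/p_u,\qquad E\zeta^2=\theta p_v/p_u .$$
For small $\theta$ the required variance is positive and of order $\theta$. So the interval exists, its length is of order $\sqrt\theta$, and $|\zeta|\le C\sqrt\theta$. Define
$$D_0=p_v+z\zeta,\qquad D_1=\theta z+p_u\zeta,$$
$$\Theta(\sigma)=(1+\theta\sigma_u\sigma_v)(1+\zeta\sigma_u)(D_0-D_1\sigma_v).$$
Then $\Theta=p_v(1+O(\sqrt\theta))$, which is positive for small $\theta$. We verify two identities.

First, the chosen moments give $ED_1=0$, $E[\zeta D_0]=0$ and $E[\zeta D_1]=\theta\,ED_0$. Hence

$$E\,\Theta(\sigma)=(1+\theta\sigma_u\sigma_v)(1-\theta\sigma_u\sigma_v)\,ED_0=(1-\theta^2)\,ED_0, \tag{12}$$

which does not depend on $\sigma$.

Second, consider the linear functional $\lambda(\varphi)=\nu\big(f\,(1+\theta\sigma_u\sigma_v)\,\varphi\big)$. Since $\nu(f)=0$,
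$$\lambda(1)=\theta z,\qquad\lambda(\sigma_u)=p_u,\qquad\lambda(\sigma_v)=p_v,\qquad\lambda(\sigma_u\sigma_v)=z.$$
Thus $\lambda(1+\zeta\sigma_u)=D_1$ and $\lambda((1+\zeta\sigma_u)\sigma_v)=D_0$. Therefore

$$\nu(f\Theta)=D_0D_1-D_1D_0=0. \tag{13}$$

Set $\nu'=\Theta\nu/\nu(\Theta)$, and reweight the law of $\zeta$ by the factor
$$\frac{\nu(\Theta)}{(1-\theta^2)ED_0}=1+O(\sqrt\theta).$$
By (12), the reweighted law is a probability measure under which $\nu'$ averages to $\nu$. Property 2 is (13). The measure $\nu'$ has the stated form, with $a=\operatorname{artanh}\zeta$ and $b=-\operatorname{artanh}(D_1/D_0)$. This gives property 3.

If $g\equiv0$, use the same construction with $p_u=p_v=1$ and $z=0$. Then (12) still holds, and (13) is automatic. ∎

### 6.2 Many fields have a bottleneck

Let $\nu_h$ be the free-boundary measure on $\Lambda$ with coupling $\beta$ and fields $h$.

**Proposition 9.** Let $\beta>\beta_c(d)$. There are $\gamma,C>0$ such that, for all large odd $\ell$, the set
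$$\mathcal H=\Big\{h\in[-2,2]^\Lambda:\ \ \nu_h(M>0),\ \nu_h(M<0)\ge\tfrac12e^{-2},\quad\nu_h(|M|=1)\le2e^{2}e^{-\gamma\ell^{d-1}}\Big\}$$
has Lebesgue measure at least $e^{-CN}$.

*Proof.* Fix $\theta\in(0,\theta_0]$ so small that $C_3\sqrt\theta\le1/(2d)$ and
$$\beta_0:=\beta-\operatorname{artanh}\theta>\max(\beta_c(d),\beta/2).$$
Start from the measure $\nu_0$ of (11). Let $f=\operatorname{sgn}M$, which is increasing and has $\nu_0(f)=0$.

Choose a Hamiltonian path $x_1,\dots,x_N$ of $\Lambda$. Apply Lemma 8 successively, once to each edge. First treat the edges off the path, in any order. Then treat $x_1x_2,\ x_2x_3,\dots$ in order, taking $u=x_i$ for the edge $x_ix_{i+1}$.

Each site receives at most $2d$ field increments, so all fields stay in $[-1,1]$ and the lemma applies at every step. At the end, every coupling equals $\beta$. We obtain a random field $h$ such that $\nu_h(M>0)=1/2$ always, and $\nu_h$ averages to $\nu_0$. By (11) and Markov's inequality,
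$$\nu_h(|M|=1)\le2e^{-\gamma\ell^{d-1}}$$
with probability at least $1/2$.

Now add an independent uniform variable in $[0,1]$ to $h_{x_N}$. This changes every probability by a factor of at most $e^2$. So the final field lies in $\mathcal H$ with probability at least $1/2$.

For $i<N$, the final value of $h_{x_i}$ is fixed when the edge $x_ix_{i+1}$ is treated. Given everything before that step, it has density at most $C_4=\max(1,C_3/\sqrt\theta)$. The same is true of $h_{x_N}$ at the last step. Hence the final field has joint density at most $C_4^N$, and $\operatorname{Leb}(\mathcal H)\ge\frac12C_4^{-N}$. ∎

### 6.3 Proof of Theorem 2

For $x\in\Lambda$, let $n_x$ be the number of neighbours of $x$ outside $\Lambda$. Let $\mathcal R$ be the event that
$$(h_x+\beta n_x)_{x\in\Lambda}\in\mathcal H\qquad\text{and}\qquad h_y\in[C_5,C_5+1]\ \text{ for all }y\in\partial\Lambda,$$
where $C_5$ is a large constant. By Proposition 9 and the density assumption,

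$$\mathbb P(\mathcal R)\ge e^{-C_6\ell^d}. \tag{14}$$

Suppose $\mathcal R$ holds. Let $\mu$ be a Gibbs measure on any domain containing $\Lambda\cup\partial\Lambda$. Given all other spins, each spin of $\partial\Lambda$ is $+$ with probability at least $(1+e^{4d\beta-2C_5})^{-1}$. Choose $C_5$ so large that
$$\mu(\sigma_{\partial\Lambda}=+\mid\sigma_\Lambda)\ge e^{-\gamma\ell^{d-1}/4}.$$
By Bayes' formula,
$$\frac{\mu(\sigma_\Lambda)}{\mu_\Lambda^+(\sigma_\Lambda)}=\frac{\mu(\sigma_{\partial\Lambda}=+)}{\mu(\sigma_{\partial\Lambda}=+\mid\sigma_\Lambda)}\in\big[e^{-\gamma\ell^{d-1}/4},\,e^{\gamma\ell^{d-1}/4}\big].$$
The measure $\mu_\Lambda^+$ is the free-boundary measure with fields $h_x+\beta n_x$. So $f=\operatorname{sgn}M$ satisfies

$$\operatorname{Var}_\mu f\ge ce^{-\gamma\ell^{d-1}/4},\qquad\mu(|M|=1)\le Ce^{-3\gamma\ell^{d-1}/4}. \tag{15}$$

**Relaxation time.** A single update can change $f$ only when $|M|=1$. Hence $\mathcal E(f)\le N\mu(|M|=1)$. By (15), $t_{\rm rel}\ge e^{\gamma\ell^{d-1}/3}$ for large $\ell$.

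Take the largest odd $\ell$ with $C_6\ell^d\le\log n$. For large $n$, the box $\Lambda_n$ contains at least $n^{3/2}$ disjoint translates of $\Lambda\cup\partial\Lambda$. The corresponding translates of $\mathcal R$ are independent, and each has probability at least $1/n$ by (14). One of them occurs with probability at least $1-e^{-\sqrt n}$. This proves the first assertion, for all boundary conditions at once.

**Autocorrelation.** Let $\mu$ be the infinite-volume Gibbs measure. Suppose $\mathcal R$ holds and $t\le e^{\gamma\ell^{d-1}/3}$. Since $|M|\ge1$, we have $\operatorname{Cov}_\mu(M,f)\ge\operatorname{Var}_\mu f$.

In the stationary process, $f$ changes sign at mean rate at most $N\mu(|M|=1)$. Hence
$$\big|\operatorname{Cov}_\mu(M,P_{t/2}f-f)\big|\le N\|P_{t/2}f-f\|_{L^1(\mu)}\le tN^2\mu(|M|=1).$$
By (15), this is at most $\frac12\operatorname{Var}_\mu f$ for large $\ell$. Reversibility and Cauchy–Schwarz now give
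$$\tfrac12\operatorname{Var}_\mu f\le\operatorname{Cov}_\mu(P_{t/2}M,f)\le\sum_{x\in\Lambda}\sqrt{\operatorname{Var}_\mu(P_{t/2}\sigma_x)}.$$

We have $\operatorname{Var}_\mu(P_{t/2}\sigma_x)=\operatorname{Cov}_\mu(\sigma_x,P_t\sigma_x)$. So the sum $\sum_{x\in\Lambda}\operatorname{Cov}_\mu(\sigma_x,P_t\sigma_x)$ is always nonnegative, and on $\mathcal R$ it is at least $e^{-C\ell^{d-1}}$. By translation invariance and (14), $\mathcal A(t)\ge e^{-C\ell^d}$. Taking the smallest odd $\ell$ with $t\le e^{\gamma\ell^{d-1}/3}$ completes the proof. ∎

## 7. Two dimensions

In the plane, the boundary of a box is one-dimensional and cannot transmit influence over long distances. Martinelli, Olivieri and Schonmann [19] established this principle without disorder. Lemma 5 gives a short proof of the disordered version that we need.

**Lemma 10.** If $d=2$ and (WSM) holds, then (B) holds with $\mathcal T_n$ the set of all boundary conditions.

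*Proof.* We may assume $x\in\Lambda_n$, since otherwise the influence vanishes. Let $r$ be large and put $u=\lfloor\sqrt r\rfloor$. For $1\le i\le r/(4u)-1$, define
$$H_i=\{y\in\Lambda_n:\|y-x\|=4ui\},\qquad A_i=\{y\in\mathbb Z^2:\big|\|y-x\|-4ui\big|\le u\}.$$
In the model $(\Lambda_n,\tau)$, an active path from $x$ to $\partial B_r(x)$ stays in $\Lambda_n$ and meets every $H_i$.

For $y\in\Lambda_n$, put $r_y=\min(u,\,n-\|y\|-1)$, and use the convention $\delta(y,-1)=1$. For $y\in H_i$, the ball $B_{r_y}(y)$ lies in $A_i$. Its fields, and the couplings on edges meeting it, are those of the original model on $\mathbb Z^2$. By Lemma 5,
$$\max_\tau\delta_n^\tau(x,r)\le\prod_i\big(1-e^{-C\Phi_i}\big),\qquad\Phi_i=\sum_{y\in H_i}\delta(y,r_y).$$
The variables $\Phi_i$ are independent and do not involve $\tau$.

Discard each $i$ for which a side of the square $\{\|y-x\|=4ui\}$ lies on a line within distance $u$ of a parallel side of $\Lambda_n$. At most four values of $i$ are discarded. For each remaining $i$ and each $0\le k\le u$, at most eight sites $y\in H_i$ have $n-\|y\|=k$. Thus, by (WSM),
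$$\mathbb E\Phi_i\le8\sum_{k\ge-1}\mathbb E\,\delta(0,k)+8r\,\mathbb E\,\delta(0,u)\le C.$$
Jensen's inequality gives $\mathbb Ee^{-C\Phi_i}\ge c$. Hence $\mathbb E\max_\tau\delta_n^\tau(x,r)\le Ce^{-c\sqrt r}$, uniformly in $n$ and $x$. ∎

**Proof of Theorem 4.** On $\mathbb Z^2$, (WSM) holds at every temperature for Gaussian fields of any positive variance. This was proved by Ding and Xia [20] and by Aizenman, Harel and Peled [11, Theorem 1.1]; the latter statement allows any mean. Lemma 10 then gives (B). Now apply Theorems 1 and 2 and the Borel–Cantelli lemma. ∎
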